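\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\sloppy

\title[Tame and wild groups]{The representation type of infinite groups and of their blocks}
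\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which groups have tame finite dimensional representation theory over an algebraically closed field, and which of their blocks are tame. This extends the theorem of Bondarenko and Drozd from finite groups to all abstract groups and all reduced affine group schemes. In characteristic $p$, a single representation whose image is not virtually diagonalizable makes every block wild, and in the absence of such a representation the blocks are assembled from blocks of finite groups. A finitely generated group is then tame exactly when all its finite quotients are. In characteristic zero, a group $G$ is tame exactly when $\sum_L\dim L\cdot\dim H^1(G,L)\leq 1$, where $L$ runs over the irreducible representations; otherwise every block is wild. As an application, $\ZZ$ and the infinite dihedral group are the only infinite, finitely generated, residually finite groups which are tame in every characteristic.
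\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Finite groups were among the first objects whose representation type was completely determined. Higman \cite{H} showed that a finite group has finitely many indecomposable representations in characteristic $p$ exactly when its Sylow $p$-subgroups are cyclic. Bondarenko and Drozd \cite{BD} showed that the only other tame cases occur for $p=2$, with dihedral, semidihedral or generalized quaternion Sylow subgroups. The same list, applied to defect groups, decides which blocks are tame, and Erdmann \cite{E} described the algebras that arise.

\vspace{.2cm}

For infinite groups the basic examples are equally old. The representations of $\ZZ$ are given by the Jordan form, whereas those of a free group of rank two are the model of a wild problem. Between these lie arithmetic groups, solvable groups, periodic groups and algebraic groups, and one is led to the following.

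\begin{problem}\label{pr}
Let $k$ be an algebraically closed field. For which groups $G$ is the category $\rep G$ of finite dimensional representations over $k$ tame? Which blocks of $\rep G$ are tame?
\end{problem}

The closest results known to us concern special classes. Makedonskyi \cite{M} studied the analogous question for finite dimensional Lie algebras in characteristic zero. Franquiz Flores and MacQuarrie \cite{FM} described the blocks of profinite groups with cyclic defect group, and with Eisele \cite{EFM} those with infinite dihedral defect group. For polynomial representations of $\GL_n$ of a fixed degree, the representation type is found in \cite{DEMN}. For finite group schemes we refer to Farnsteiner and Skowro\'nski \cite{F,FS}. Bass, Lubotzky, Magid and Mozes \cite{BLMM} studied finitely generated groups with finitely many irreducible representations in each dimension. We know of no earlier answer to Problem \ref{pr} for arbitrary groups, or for finitely generated ones.

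\vspace{.2cm}

We answer both parts of the problem, for all abstract groups and all reduced affine group schemes. The latter include linear algebraic groups and profinite groups. Tameness is understood in Simson's sense \cite{Si}, one dimension vector at a time. By a theorem of Iovanov \cite{I}, it can be tested on the finite dimensional algebras through which single representations factor. Our task is therefore to recognize these algebras, or to find a wild one among them. The tools for this are recalled in Section \ref{s.tests}.

\vspace{.2cm}

Section \ref{s.p} treats characteristic $p$. If some representation of $G$ has an image which is not virtually diagonalizable, we show that infinitely many arrows end at each vertex of the Ext quiver, so every block is wild. If there is no such representation, each block of each algebraic quotient of $G$ is a block of a finite group, and its defect group decides its type. This is Theorem \ref{t.p}.

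\vspace{.2cm}

In characteristic zero, treated in Section \ref{s.0}, the answer depends on one number,
$$u(G)=\sum_{L}\dim L\cdot \dim H^1(G,L)\ \in\{0,1,2,\dots,\infty\},$$
where $L$ runs over the isomorphism classes of simple objects of $\rep G$. The category is semisimple if $u(G)=0$. All indecomposables are uniserial if $u(G)=1$. Every block is wild if $u(G)\geq 2$. This is Theorem \ref{t.0}. The Ext quiver does not suffice here, as the example of $\ZZ^2$ shows. We use modules of Loewy length three, and obtain enough of them from the polynomial growth of the coefficient coalgebras of tensor powers.

\vspace{.2cm}

In Section \ref{s.fg} we specialize to finitely generated groups. In characteristic $p$ the criterion then involves only the finite quotients. In characteristic zero we list the one-parameter families in the tame case. We also find the infinite residually finite groups which are tame in all characteristics. We do not classify the tame \emph{non-reduced} group schemes; what remains to be done for them is stated in Section \ref{s.q}.

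\vspace{.2cm}

Throughout, $k$ is algebraically closed, and representations are finite dimensional unless stated otherwise. We refer to \cite{ARS} for finite dimensional algebras and to \cite{DG,J} for algebraic groups. A \emph{group} is an abstract group or a reduced affine group scheme over $k$. An abstract group has the same representations as its proalgebraic completion, which is a reduced affine group scheme. In either case $\rep G$ is the category of finite dimensional comodules over a commutative Hopf algebra $\Oo(G)$, and $H^1(G,L)=\Ext^1_G(k,L)$.

For $M\in\rep G$, let $G_M$ be the Zariski closure of the image of $G$ in $\GL(M)$. It is a linear algebraic group, and $\rep G$ is the directed union of the full subcategories $\rep G_M$, each closed under subquotients. The image of $G$ is virtually diagonalizable if and only if the identity component $G_M^\circ$ is a torus.

\section{Finite subcategories and two tests for wildness}\label{s.tests}

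Let $\Cc$ be the category of finite dimensional comodules over a coalgebra $C$. One calls $\Cc$ \emph{tame} if, for each dimension vector, all but finitely many indecomposables with that dimension vector lie in finitely many one-parameter families \cite{Si}. Finite type is included in tame type. One calls $\Cc$ \emph{wild} if there is an exact linear functor from the representations of the $3$-Kronecker quiver to $\Cc$ which preserves indecomposability and reflects isomorphism classes. A group is tame, or wild, if $\rep G$ is.

The \emph{blocks} of $\Cc$ are the Serre subcategories given by the connected components of its Ext quiver. Each block is the comodule category of a subcoalgebra, and each indecomposable lies in one block.

For $M\in\Cc$, let $\cf(M)\subseteq C$ be the span of the matrix coefficients of $M$, and put $A_M=\cf(M)^*$. This is a finite dimensional algebra acting faithfully on $M$. Its modules are the subquotients of the powers $M^n$. Every finite dimensional subcoalgebra of $C$ has the form $\cf(M)$. We use the following extension of Drozd's dichotomy \cite{Dr}.

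\begin{theorem}[Iovanov {\cite[Section 2]{I}}]\label{t.local}
Let $\Cc$ be as above.
\begin{itemize}
\item[(a)] $\Cc$ is tame if and only if every $A_M$ is tame, and it is wild if and only if some $A_M$ is wild. Exactly one of these cases occurs.
\item[(b)] If $\Cc$ is tame, the objects of any given dimension vector are all modules over a single algebra $A_M$.
\end{itemize}
\end{theorem}

Call a finite $p$-group \emph{tame} if it is cyclic, or if $p=2$ and it is dihedral (the Klein four group included), semidihedral or generalized quaternion.

\begin{theorem}[{\cite{BD,H}; see also \cite{E}}]\label{t.BD}
In characteristic $p$, a block of a finite group is tame if and only if its defect groups are tame. It is of finite type if and only if they are cyclic. In particular, a finite group is tame if and only if its Sylow $p$-subgroups are tame.
\end{theorem}

We will use some elementary properties of tame $p$-groups. Their subgroups are tame. Each is generated by two elements and has a cyclic subgroup of index at most $2$. None contains $(\ZZ/p)^3$ or $\ZZ/p^2\times\ZZ/p$.

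\subsection*{The tests}

For a simple object $L$ of $\Cc$, put
$$v(L)=\sum_Y\dim\Ext^1(Y,L),$$
where $Y$ runs over the simple objects. Let $Z(L)$ be the second socle of the injective hull of $L$ among all comodules. Then $Z(L)/L$ is semisimple of length $v(L)$, and every non-split extension of a simple object by $L$ embeds in $Z(L)$.

\begin{lemma}\label{l.val}
If $v(L)\geq 5$, the block of $L$ is wild.
\end{lemma}
\begin{proof}
Choose $L\subset Z\subseteq Z(L)$ with $Z/L$ of length five. As $Z$ has simple socle, it lies in the block of $L$. The algebra $A_Z$ has radical square zero, and its separated quiver has a vertex meeting at least five edges. No Dynkin or Euclidean graph has such a vertex. Hence $A_Z$ is wild, and Theorem \ref{t.local} applies.
\end{proof}

The second test is the usual count of parameters; compare \cite{dlP}.

\begin{lemma}\label{l.count}
Let $A$ be a tame finite dimensional algebra, and $(M_z)_{z\in \mathcal Z}$ an algebraic family of $d$-dimensional $A$-modules. Suppose that $\dim\{z\mid M_z\cong N\}\leq e$ for every module $N$. Then $\dim\mathcal Z\leq d+e$.
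\end{lemma}
\begin{proof}
A module of dimension $d$ has at most $d$ indecomposable summands. So there is a family $(N_y)_{y\in\mathcal Y}$, over a possibly reducible variety with $\dim\mathcal Y\leq d$, which meets every isomorphism class of dimension $d$. The constructible set $\{(z,y)\mid M_z\cong N_y\}$ maps onto $\mathcal Z$, and its fibres over $\mathcal Y$ have dimension at most $e$.
\end{proof}

\section{Groups in positive characteristic}\label{s.p}

In this section $k$ has characteristic $p>0$. We first consider groups of finite type, distinguishing whether or not the identity component is a torus.

\subsection*{Groups with non-toral identity component}

Here reducedness plays no role, and we allow group schemes. Recall that a connected linear algebraic group which is not a torus contains a copy of $\mathbb G_a$. The next proof uses tensor products with modules trivial on a Frobenius kernel, as in Steinberg's tensor product theorem.

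\begin{lemma}\label{l.conn}
Let $G$ be a connected affine group scheme of finite type such that $G_{\rm red}$ is not a torus. Then $v(L)=\infty$ for every simple $G$-module $L$.
\end{lemma}
\begin{proof}
Suppose that $v(L)$ is finite, so that $Z=Z(L)$ is finite dimensional. Let $G_r$ be the $r$-th Frobenius kernel.

The kernels of the maps $\Oo(G)\to\Oo(G_r)$ form a descending chain of Hopf ideals. Their intersection defines a closed subgroup scheme which contains every $G_r$. This subgroup has the same completed local ring at the identity as $G$, so it is open, and therefore equals $G$. Hence the intersection is zero, and we may fix $r$ such that $\cf(Z)\to\Oo(G_r)$ is injective. Dually, $\Oo(G_r)^*\to A_Z$ is surjective. It follows that
\begin{equation}\label{e.sub}
\text{every $G_r$-submodule of $Z$ is a $G$-submodule.}
\end{equation}
In particular $L$ is simple over $G_r$, and $\End_{G_r}(L)=k$.

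The connected group scheme $\overline G=G/G_r$ has the same $k$-points as $G$. So it has a point of order $p$, and is not diagonalizable. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, $\rep\overline G$ is not semisimple. Choose simple $\overline G$-modules with $\Ext^1(Y_1,Y_2)\neq0$. Then $\Ext^1(Y_1\otimes Y_2^*,k)\neq 0$. Passing to a composition factor, we get a non-split sequence of $\overline G$-modules
$$0\to k\to X\to Y\to 0$$
with $Y$ simple.

Consider the $G$-module $L\otimes X$. Over $G_r$ it is a direct sum of copies of $L$. A $G$-submodule $N$ of it thus equals $L\otimes X'$, where $X'=\Hom_{G_r}(L,N)$ is a $G$-submodule of $\Hom_{G_r}(L,L\otimes X)=X$. Hence $L\otimes X$ is uniserial of length two with socle $L$, and it embeds in $Z$. But it is semisimple over $G_r$, so by \eqref{e.sub} it is semisimple over $G$. This is a contradiction.
\end{proof}

\begin{proposition}\label{p.wild}
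Let $G$ be an affine group scheme of finite type such that $(G^\circ)_{\rm red}$ is not a torus. Then $v(L)=\infty$ for every simple $G$-module $L$, and every block of $\rep G$ is wild.
\end{proposition}
\begin{proof}
By Clifford's argument, simple $G$-modules are semisimple over $G^\circ$. Let $L_0$ be a simple $G^\circ$-summand of $L$. Since $G/G^\circ$ is a finite constant group, induction from $G^\circ$ is exact and is left adjoint to restriction. So for every simple $G^\circ$-module $Y_0$,
\begin{align*}
\dim\Ext^1_{G^\circ}(Y_0,L_0)&\leq\dim\Ext^1_G(\Ind Y_0,L)\\
&\leq\sum_Y[\Ind Y_0:Y]\,\dim\Ext^1_G(Y,L),
\end{align*}
where $Y$ runs over the simple $G$-modules.

The restriction of $\Ind Y_0$ to $G^\circ$ is the sum of the conjugates of $Y_0$. Thus a given $Y$ occurs in $\Ind Y_0$ for only finitely many $Y_0$. If $v(L)$ were finite, summing over $Y_0$ would show that $v(L_0)$ is finite, against Lemma \ref{l.conn}. The last assertion follows from Lemma \ref{l.val}.
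\end{proof}

\subsection*{Finite extensions of tori}

\begin{proposition}\label{p.torus}
Let $G$ be a linear algebraic group such that $T=G^\circ$ is a torus, and let $\pi=G/T$. Every block of $\rep G$ is equivalent, by restriction, to a block of a finite subgroup $F\subseteq G(k)$. Moreover, $F$ maps onto $\pi$ with kernel of order prime to $p$.
\end{proposition}
\begin{proof}
Let $n=|\pi|$. The class of $G(k)$ in $H^2(\pi,T(k))$ is killed by $n$. Since $T(k)$ is divisible, this class comes from $H^2(\pi,T(k)[n])$. Hence some finite subgroup $F_0\subseteq G(k)$ maps onto $\pi$.

For a $\pi$-orbit $\Omega$ of characters of $T$, let $\rep_\Omega G$ consist of the modules all of whose $T$-weights lie in $\Omega$. The category $\rep G$ is the direct sum of these subcategories, so each block lies in one of them. Fix $\Omega$, and choose $m$ prime to $p$ such that the characters in $\Omega$ have distinct restrictions to $T(k)[m]$. Put
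$$F=T(k)[m]\,F_0,\qquad S=F\cap T(k).$$
The abelian group $S$ has order prime to $p$, because $T(k)$ has no $p$-torsion. Let $e_\chi\in kS$ be the idempotent of $\chi|_S$. Then $e=\sum_{\chi\in\Omega}e_\chi$ is a central idempotent of $kF$.

Restriction sends $\rep_\Omega G$ to the category of $kFe$-modules. Conversely, on a $kFe$-module $N$, let $T$ act on $e_\chi N$ through $\chi$. This action agrees with that of $F$ on $S$. It is compatible with conjugation by $F$, since $f e_\chi f^{-1}=e_{f\chi}$. It therefore defines an action of $G=TF$, which is regular on each coset of $T$. The two constructions are mutually inverse, on objects and on morphisms. As $kFe$ is a product of blocks of $kF$, the result follows.
\end{proof}

By a \emph{defect group} of a block of such a group $G$ we mean a defect group of a corresponding block of $F$. It embeds in $\pi$. By Theorem \ref{t.BD}, whether it is tame does not depend on the choice of $F$.

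\subsection*{The classification}

\begin{theorem}\label{t.p}
Let $G$ be a group, and let $k$ have characteristic $p>0$.
\begin{itemize}
\item[(i)] If $G_M^\circ$ is not a torus for some $M\in \rep G$, then every block of $\rep G$ is wild.
\item[(ii)] Suppose that every $G_M^\circ$ is a torus. A block $\Bb$ of $\rep G$ is tame if and only if, for every $M$, all blocks of $\rep G_M$ contained in $\Bb$ have tame defect groups.
\item[(iii)] $G$ is tame if and only if every $G_M^\circ$ is a torus and every finite quotient of $G$ has tame Sylow $p$-subgroups.
\item[(iv)] If $p$ is odd, a tame block has only finitely many indecomposables of each dimension vector.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $L$ be simple. The group $G_{L\oplus M}$ maps onto $G_M$, so its identity component is not a torus. By Proposition \ref{p.wild}, the block of $L$ in $\rep G_{L\oplus M}$ is wild. It is contained in the block of $L$ in $\rep G$.

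(ii) A block of $\rep G_M$ which meets $\Bb$ is contained in $\Bb$. If one of these blocks has a defect group which is not tame, then it is wild by Proposition \ref{p.torus} and Theorem \ref{t.BD}, and so is $\Bb$. Suppose instead that they all have tame defect groups, and let $M\in\Bb$. Decomposing $M$ along the blocks of $\rep G_M$ shows that $A_M$ is a quotient of a finite product of tame blocks of finite groups. So $A_M$ is tame, and $\Bb$ is tame by Theorem \ref{t.local}(a).

(iii) The conditions are necessary by (i) and Theorem \ref{t.BD}. If they hold, the defect groups in (ii) embed in the finite quotients $G_M/G_M^\circ$, and are therefore tame. Thus all blocks are tame, and so is every $A_M$.

(iv) By Theorem \ref{t.local}(b), the modules in question are modules over a single algebra $A_M$, with $M$ in the block. By (i) and the proof of (ii), $A_M$ is a quotient of a finite product of blocks with cyclic defect groups. So it is of finite type.
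\end{proof}

For algebraic groups, the criterion takes the same form as for finite groups.

\begin{corollary}
A linear algebraic group $G$ in characteristic $p$ is tame if and only if every finite $p$-subgroup of $G(k)$ is tame.
\end{corollary}
\begin{proof}
If $G^\circ$ is not a torus, then $G$ is wild, and $G(k)\supseteq\mathbb G_a(k)\supseteq(\ZZ/p)^3$. Suppose that $G^\circ$ is a torus. Then $G$ is tame if and only if the Sylow $p$-subgroups of $\pi=G/G^\circ$ are tame. Every finite $p$-subgroup of $G(k)$ embeds in $\pi$, and by Proposition \ref{p.torus} the Sylow $p$-subgroups of $\pi$ lift to $G(k)$.
\end{proof}

\section{Groups in characteristic zero}\label{s.0}

Now let $k$ have characteristic zero. All affine group schemes are then reduced, so the results of this section apply to every neutral Tannakian category over $k$.

Suppose first that $G$ is a linear algebraic group. Write $G=U\rtimes R$, with $U$ unipotent and $R$ reductive, not necessarily connected. The simple $G$-modules are the simple $R$-modules, and $V=U/[U,U]$ is an $R$-module. For an $R$-module $N$ we have $H^1(G,N)=H^1(U,N)^R=\Hom_R(V,N)$. Hence, for simple modules $L$ and $L'$,
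\begin{equation}\label{e.ext}
\Ext^1_G(L,L')=\Hom_R(V\otimes L,L'),\qquad\text{and}\qquad u(G)=\dim V.
\end{equation}
For an arbitrary group, $\Ext^1_G$ is the directed union of the spaces $\Ext^1_{G_M}$. Therefore
\begin{equation}\label{e.sup}
u(G)=\sup_M u(G_M).
\end{equation}

For an $R$-module $W$, write $e(W)=\dim\End_R(W)$. The following estimate is a form of the familiar amenability of the dual of a reductive group.

\begin{lemma}\label{l.growth}
Let $L$ be a simple $R$-module and $X$ an $R$-module with $\dim X\geq3$. There is $j\geq0$ such that $W=X^{\otimes j}\otimes L$ satisfies $e(X\otimes W)>4\,e(W)$.
\end{lemma}
\begin{proof}
Put $W_j=X^{\otimes j}\otimes L$. If the claim fails, then $e(W_j)\leq4^j$ for all $j$. Write $W_j=\bigoplus_\lambda L_\lambda^{m_\lambda}$, with the $L_\lambda$ distinct and simple, and all $m_\lambda>0$. The Cauchy--Schwarz inequality gives
$$9^j\leq(\dim W_j)^2\leq\Big(\sum_\lambda m_\lambda^2\Big)\Big(\sum_\lambda(\dim L_\lambda)^2\Big)=e(W_j)\,\dim\cf(W_j).$$
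The space $\cf(W_j)$ is spanned by products of $j$ matrix coefficients of $X$ and one of $L$. Since $\Oo(R)$ is commutative, its dimension is bounded by a polynomial in $j$. Thus $(9/4)^j$ is bounded by a polynomial in $j$, which is absurd.
\end{proof}

\begin{proposition}\label{p.0}
If $G$ is a linear algebraic group with $u(G)\geq2$, then every block of $\rep G$ is wild.
\end{proposition}
\begin{proof}
We may replace $G$ by its quotient $V\rtimes R$, which has the same simple modules. A $G$-module is then an $R$-module with an equivariant action of the symmetric algebra $S(V)$, in which $V$ acts nilpotently.

Fix a simple module $L$. The module $X=S^2V$ has dimension at least $3$. Choose $W=X^{\otimes j}\otimes L$ as in Lemma \ref{l.growth}, and put
$$P=\big(S(V)/(V)^3\big)\otimes W=W\oplus(V\otimes W)\oplus(X\otimes W).$$
Each composition factor of $P$ is a summand of some $V^{\otimes i}\otimes L$. By \eqref{e.ext} and induction on $i$, it lies in the block of $L$. So $P$ belongs to this block, and it suffices to show that $A_P$ is not tame.

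Let $n\geq1$, and let $K$ run over the $R$-submodules of $X\otimes W^{2n}$ isomorphic to $(X\otimes W)^n$. If $m_\lambda$ are the multiplicities of the simple modules in $X\otimes W$, these submodules form the variety
$$\prod_\lambda\operatorname{Gr}(nm_\lambda,2nm_\lambda),\qquad\text{of dimension }n^2\,e(X\otimes W).$$
Each $K$ is annihilated by $V$, so it is a $G$-submodule of $P^{2n}$. Over an open cell of this variety, the quotients $M_K=P^{2n}/K$ form an algebraic family of $A_P$-modules.

We have $M_K/VM_K=W^{2n}$, and $K$ is the kernel of the multiplication map
$$S^2V\otimes(M_K/VM_K)\longrightarrow V^2M_K.$$
This map is well defined because $V^3M_K=0$, and it is natural in the module. So an isomorphism $M_K\cong M_{K'}$ induces $g\in\Aut_R(W^{2n})$ with $(1\otimes g)K=K'$. Each isomorphism class therefore occurs on a subset of dimension at most $4n^2e(W)$.

If $A_P$ were tame, Lemma \ref{l.count} would give
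$$n^2\big(e(X\otimes W)-4e(W)\big)\leq 2n\dim P$$
for all $n$. This contradicts the choice of $W$.
\end{proof}

\begin{theorem}\label{t.0}
Let $G$ be a group, and let $k$ have characteristic zero.
\begin{itemize}
\item[(i)] If $u(G)=0$, then $\rep G$ is semisimple.
\item[(ii)] If $u(G)=1$, let $\chi$ be the one-dimensional representation with $H^1(G,\chi)\neq0$. For each simple $L$ and each $n\geq1$ there is a unique indecomposable with top $L$ and length $n$. It is uniserial, with factors $L,\chi\otimes L,\dots,\chi^{n-1}\otimes L$. There are no other indecomposables.
\item[(iii)] If $u(G)\geq2$, then every block of $\rep G$ is wild.
\end{itemize}
In particular, $G$ is tame if and only if $u(G)\leq1$.
\end{theorem}
\begin{proof}
(i) By \eqref{e.ext} and \eqref{e.sup}, every $G_M$ is reductive.

(ii) For all sufficiently large $M$, the group $G_M$ has $V\cong\chi$. By \eqref{e.ext}, $\Ext^1_G(L,L')$ is one-dimensional if $L'\cong\chi\otimes L$, and is zero otherwise. So in the quiver of any $A_M$, at most one arrow starts and at most one arrow ends at each vertex. Thus $A_M$ is a Nakayama algebra. Its indecomposables are uniserial, and are determined by their top and length. Any two representations are modules over a common $A_M$, which gives uniqueness. For existence, take $\big(S(V)/(V)^n\big)\otimes L$, which has simple top $L$.

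(iii) Given a simple module $L$, use \eqref{e.sup} to choose $M$ with $L\in\rep G_M$ and $u(G_M)\geq2$. Now apply Proposition \ref{p.0}.
\end{proof}

\begin{corollary}\label{c.index}
If $\Gamma_0$ is a subgroup of finite index in an abstract group $\Gamma$, then $u(\Gamma_0)=u(\Gamma)$. Hence, in characteristic zero, tameness is a commensurability invariant.
\end{corollary}
\begin{proof}
Restriction and induction preserve semisimplicity. Let $L_0$ and $L$ run over the simple modules of $\Gamma_0$ and $\Gamma$. Shapiro's lemma gives
$$u(\Gamma_0)=\sum_L\dim H^1(\Gamma,L)\sum_{L_0}[\Ind L_0:L]\dim L_0 .$$
By Frobenius reciprocity, the inner sum is $\dim L$.
\end{proof}

\begin{remark}
The representations of a Lie algebra of any dimension form a neutral Tannakian category, so Theorem \ref{t.0} applies to them, with Lie algebra cohomology. In particular, if $\mathfrak s$ is semisimple and $I$ is an $\mathfrak s$-module with $2\leq\dim I<\infty$, then $\mathfrak s\ltimes I$ is wild. This includes $\mathfrak{sl}_2\ltimes k^2$. We point this out because the list of tame Lie algebras in the preprint \cite{M} contains a semidirect product $\mathfrak{sl}_2\ltimes I$.
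\end{remark}

\section{Finitely generated groups}\label{s.fg}

Let $\Gamma$ be a finitely generated group, and let $D_\infty$ denote the infinite dihedral group.

\subsection*{Positive characteristic}

The condition on tori in Theorem \ref{t.p}(iii) is now redundant. The proof uses Malcev's congruence quotients.

\begin{theorem}\label{t.fgp}
In characteristic $p>0$, a finitely generated group is tame if and only if all its finite quotients have tame Sylow $p$-subgroups.
\end{theorem}
\begin{proof}
Assume that the finite quotients of $\Gamma$ have tame Sylow $p$-subgroups. By Theorem \ref{t.p}(iii), we have only to show that the image $\Delta\subseteq\GL_d(k)$ of any representation is virtually diagonalizable.

The group $\Delta$ lies in $\GL_d(B)$ for a finitely generated subring $B$ of $k$. Let $\mathfrak m$ be a maximal ideal of $B$, and let $\Delta_i$ be the kernel of $\Delta\to\GL_d(B/\mathfrak m^i)$. Each $\Delta/\Delta_i$ is a finite quotient of $\Gamma$, and $\Delta_1/\Delta_i$ is a $p$-subgroup of it. So $\Delta_1/\Delta_i$ is tame, and its squares commute. By Krull's intersection theorem, $\bigcap_i\Delta_i=1$. Hence the squares in $\Delta_1$ generate an abelian subgroup $\Lambda$. It has finite index, since $\Delta_1$ is finitely generated.

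A unipotent element of $\GL_d(k)$ has order dividing $p^d$. So the $p^d$-th powers in $\Lambda$ are commuting semisimple elements. They form a diagonalizable subgroup, which has finite index because $\Lambda$ is a finitely generated abelian group.
\end{proof}

\subsection*{Characteristic zero}

Tameness for each dimension vector says nothing, a priori, about families of simple modules. The next result shows that these are controlled too. Write $J_n(t)$ for the representation of $\ZZ$ given by the Jordan block of size $n$ with eigenvalue $t\in k^\times$.

\begin{theorem}\label{t.fg0}
Let $k$ have characteristic zero, and let $\Gamma$ be finitely generated. Then $\Gamma$ is tame if and only if the following two conditions hold:
\begin{itemize}
\item[(a)] every subgroup of finite index has first Betti number at most $1$;
\item[(b)] $H^1(\Gamma,L)=0$ for every simple $L$ with infinite image.
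\end{itemize}
If $u(\Gamma)=0$, there are finitely many indecomposables in each dimension. If $u(\Gamma)=1$, then $\Gamma$ maps onto $\ZZ$ or $D_\infty$. Let $\Gamma_0$ be the preimage of the translation subgroup $\ZZ$. Then, in each dimension, all but finitely many indecomposables belong to finitely many families
$$\Ind_{\Gamma_0}^{\Gamma}\big(\rho\otimes J_n(t)\big),\qquad t\in k^\times,$$
with $\rho$ a simple $\Gamma_0$-module.
\end{theorem}
\begin{proof}
Suppose that $u(\Gamma)=1$, and let $\chi$ be as in Theorem \ref{t.0}. If $\chi$ had infinite image, then $\Gamma$ would map onto $\ZZ$, so that $H^1(\Gamma,k)\neq0$ and $u(\Gamma)\geq2$. Hence $\Gamma_0=\ker\chi$ has finite index. We have
$$0\neq H^1(\Gamma,\chi)=\Hom(\Gamma_0,\chi)^{\Gamma/\Gamma_0},$$
and $u(\Gamma_0)=1$ by Corollary \ref{c.index}. So the largest torsion-free abelian quotient of $\Gamma_0$ is given by a surjection $\varphi:\Gamma_0\to\ZZ$, and $\Gamma$ acts on this quotient through $\chi$. It follows that $\chi$ takes values in $\{\pm1\}$, and that $\Gamma/\ker\varphi$ is $\ZZ$ or $D_\infty$.

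This proves (b) for tame $\Gamma$, and (a) follows from Corollary \ref{c.index}. Conversely, if $N$ is normal of finite index, the simple modules of $\Gamma/N$ contribute $\dim H^1(\Gamma,k[\Gamma/N])=\dim H^1(N,k)$ to $u(\Gamma)$. So (a) and (b) give $u(\Gamma)\leq1$.

To count simple modules we use Weil's tangent space argument \cite{W}. Let $\rho$ be a simple module of dimension $d$. The module $\End_k(\rho)$ is semisimple and contains the trivial module once. The tangent space of the representation variety at $\rho$ embeds in the space of $1$-cocycles with values in $\End_k(\rho)$.

If $u(\Gamma)=0$, this space has dimension $d^2-1$, so the conjugacy class of $\rho$ is open. Hence there are finitely many simple modules of dimension $d$.

If $u(\Gamma)=1$, apply the argument to $\Gamma_0$. The space of cocycles now has dimension $d^2$. The group $\mathrm{PGL}_d\times\mathbb G_m$ acts on the simple representations, by conjugation and by $\rho\mapsto\rho\otimes t^\varphi$. Determinants and Schur's lemma show that the stabilizers are finite. So the orbits have dimension $d^2$ and are open, and there are finitely many of them.

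The module $\rho\otimes J_n(t)$ has the same endomorphism ring as $J_n(t)$, because the non-trivial summands of $\End_k(\rho)$ contribute nothing. It is thus indecomposable. By Theorem \ref{t.0}(ii), every indecomposable $\Gamma_0$-module is of this form. This finishes the proof if $\Gamma_0=\Gamma$.

Otherwise, let $\sigma\in\Gamma\setminus\Gamma_0$. Every indecomposable $\Gamma$-module is a summand of $\Ind N$, for an indecomposable $\Gamma_0$-module $N=\rho\otimes J_n(t)$ of no larger dimension. The module $\Ind N$ is indecomposable unless $N^\sigma\cong N$. In that case $\rho^\sigma\otimes t^{-\varphi}\cong\rho\otimes t^{\varphi}$. For fixed $\rho$, taking determinants leaves only finitely many $t$.
\end{proof}

\subsection*{All characteristics at once}

\begin{theorem}\label{t.all}
An infinite, finitely generated, residually finite group is tame in every positive characteristic if and only if it is $\ZZ$ or $D_\infty$. These two groups are also tame in characteristic zero.
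\end{theorem}
\begin{proof}
The groups $\ZZ$ and $D_\infty$ are tame by Theorems \ref{t.fgp} and \ref{t.0} and Corollary \ref{c.index}.

Conversely, let $\Gamma$ be as in the statement and tame in every positive characteristic. All Sylow subgroups of all subgroups of its finite quotients are tame, and hence $2$-generated. Guralnick \cite{Gu} and Lucchini \cite{Lu} proved that a finite group with $d$-generated Sylow subgroups is $(d+1)$-generated. So the finite quotients of $\Gamma$ have rank at most $3$. By Mann and Segal \cite{MS}, a finitely generated residually finite group whose finite quotients have bounded rank is virtually solvable.

Take a solvable normal subgroup of finite index, and the last term of its derived series which has finite index. This term has infinite abelianization. Hence $\Gamma$ has a quotient with a normal subgroup $\ZZ^r$ of finite index, where $r\geq1$. Some finite quotient of $\Gamma$ then contains $(\ZZ/3)^r$, so $r=1$. Thus $\Gamma$ has an infinite virtually cyclic quotient, and it maps onto $\ZZ$ or $D_\infty$. Let $K$ be the kernel.

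Suppose that $K\neq1$. Choose a normal subgroup $N$ of finite index with $K\not\subseteq N$. The group $\Gamma'=\Gamma/(K\cap N)$ is infinite and virtually cyclic, and has the non-trivial finite normal subgroup $K'=K/(K\cap N)$. Let $\langle z\rangle$ be an infinite cyclic normal subgroup of finite index in $\Gamma'$. It meets $K'$ trivially, so it commutes with $K'$. If $p$ divides $|K'|$, the finite group $\Gamma'/\langle z^{p^2}\rangle$ contains $\ZZ/p^2\times\ZZ/p$. This contradicts tameness in characteristic $p$.
\end{proof}

In a single characteristic there are many more tame groups.

\begin{example}
(1) Let $\Gamma=\langle a,t\mid tat^{-1}=a^n\rangle$, with $n\geq2$. Then $\Gamma$ is tame if and only if the characteristic is a prime dividing $n$.

Indeed, in a finite quotient the image of $a$ generates a normal subgroup of order prime to $n$, with cyclic quotient. So the Sylow $p$-subgroups are cyclic if $p\mid n$. If $p\nmid n$, there is a quotient $\ZZ/p^2\rtimes\ZZ/(p^3(p-1))$, which contains $\ZZ/p^2\times\ZZ/p^2$. In characteristic zero, both the trivial character and the character $t\mapsto n$ have non-zero $H^1$.

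(2) An infinite, finitely generated, residually finite $q$-group, such as the first Grigorchuk group for $q=2$, is tame if and only if the characteristic is not $q$.

In characteristic zero, its representations have finite image by Schur's theorem. In characteristic $p\neq q$, Theorem \ref{t.fgp} applies. If it were tame in characteristic $q$, its squares would commute, and it would be finite.

(3) For $n\geq3$, the complex representations of $\SL_n(\ZZ)$ are semisimple \cite[\S16]{BMS}. By the K\"unneth formula, $u(\SL_n(\ZZ)\times\ZZ^r)=r$. So $\SL_n(\ZZ)\times\ZZ$ is tame over $\mathbb C$, while every block of $\SL_n(\ZZ)\times\ZZ^2$ is wild. In characteristic $p$, the quotient $\SL_n(\ZZ/p^2)$ contains $(\ZZ/p)^3$, so $\SL_n(\ZZ)$ is wild.
\end{example}

\section{Questions}\label{s.q}

For a non-reduced affine group scheme of finite type, Proposition \ref{p.wild} shows that a tame block can exist only if $(G^\circ)_{\rm red}$ is a torus. We have not settled the remaining case. It contains all finite group schemes, for which \cite{F,FS} give extensive results, and one may hope for a reduction to them.

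\begin{question}
Is an affine group scheme of finite type in characteristic $p$ tame if and only if all its finite subgroup schemes are tame?
\end{question}

Theorem \ref{t.fg0} bounds the families of representations by dimension, rather than by dimension vector. We have given such a description only in characteristic zero.

\begin{question}
Let $\Gamma$ be finitely generated and tame in characteristic $p$. Can its one-parameter families of representations of a given dimension be listed explicitly, in terms of its virtually cyclic quotients?
\end{question}

\end{document}
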